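\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\pt}{\mathsf p}
\newcommand{\E}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\br}[1]{\big\langle #1\big\rangle}
\newcommand{\nbr}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\ssum}{\sideset{}{^*}\sum}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Double ramification integrals on K3 surfaces]{Double ramification integrals on K3 surfaces via the Fock space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
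We prove a closed formula for the integrals of the double ramification cycle against primary insertions in the reduced Gromov--Witten theory of a K3 surface. It holds for every primitive class, every genus and every ramification profile. The formula was conjectured by Oberdieck and made explicit by van Ittersum, Oberdieck and Pixton.

These integrals are the K3 analogue of double Hurwitz numbers, and the proof resembles Johnson's calculation of the latter: we regard them as matrix coefficients on a Fock space, and remove insertions by merging them two at a time.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsubsection{Double ramification integrals}
Let $a=(a_1,\dots,a_n)$ be integers with sum zero. The double ramification cycle $\DR_g(a)\in H^{2g}(\Mbar_{g,n})$ is the virtual class of the curves that admit a map to $\PP^1$ with zeros and poles of orders $a_i$ at the marked points. Double Hurwitz numbers count such maps with their other branch points fixed. Here we ask instead that the curve also map to a K3 surface.

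Let $S$ be a projective K3 surface, $\beta$ a primitive effective curve class, and $V=H^*(S,\C)$. An \emph{insertion} $\gamma[a]$ is a class $\gamma\in V$ together with an integer \emph{weight} $a$. For a list of insertions of total weight zero, we define the \emph{correlator}
\begin{equation*}
\br{\gamma_1[a_1]\cdots\gamma_n[a_n]}_\beta=\sum_{g\ge0}(-1)^gz^{2g-2+n}\int_{[\Mbar_{g,n}(S,\beta)]^{\mathrm{red}}}\DR_g(a)\prod_{i=1}^n\mathrm{ev}_i^*\gamma_i .
\end{equation*}
We set $\DR_0=1$, and $\DR_g=(-1)^g\lambda_g$ when $n=0$. The integrals are the connected rubber invariants of $S\times\PP^1$. The reduced class has dimension $g+n$, so a correlator of homogeneous classes vanishes unless their complex degrees add up to $n$.

\subsubsection{}
Theorem \ref{thm-main} evaluates all of these correlators. We state it in Section \ref{sec-results} and outline the proof in Section \ref{sec-technique}. Section \ref{sec-fock} lists the facts we take from the literature and derives two commutation relations. Section \ref{sec-main} proves the theorem, and Section \ref{sec-cons} draws some consequences.

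\subsection{Statement of Results}\label{sec-results}

\subsubsection{The functions $\varphi_m$ and $\varphi_{m,n}$}
Write $D=q\frac{d}{dq}$, and use a prime for $\frac{d}{dz}$. Let $\varsigma(z)=e^{z/2}-e^{-z/2}$ and
\begin{equation*}
\Theta(z)=\varsigma(z)\prod_{k\ge1}\frac{(1-e^zq^k)(1-e^{-z}q^k)}{(1-q^k)^2},\qquad
\Delta=q\prod_{k\ge1}(1-q^k)^{24},\qquad E_2=D\log\Delta .
\end{equation*}
For integers $m,n$, put
\begin{equation}\label{eq-phi}
\varphi_m=\frac1{2\pi i}\oint\left(\frac{\Theta(x+z)}{\Theta(x)}\right)^{m}dx,\qquad
\varphi_{m,n}=\frac{m\varphi_mD\varphi_n+n\varphi_nD\varphi_m}{m+n},
\end{equation}
where the contour is a small circle enclosing $0$ and $-z$.

The second formula needs a comment when $m+n=0$. Write $\Theta(x)=xe^{\ell(x)}$. The integrand is $(1+z/x)^me^{m(\ell(x+z)-\ell(x))}$, so each coefficient of $\varphi_m$, as a series in $z$ and $q$, is a polynomial in $m$. The substitution $x\mapsto-x-z$ shows that these polynomials are odd, and the part of $\varphi_m$ linear in $m$ is $mz$. The numerator of $\varphi_{m,n}$ is therefore divisible, coefficient by coefficient, by $m^2n^2(m+n)$. We take the quotient as a polynomial.

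\subsubsection{The main theorem}
Let $\pt\in H^4(S)$ be the class of a point, and write $\gamma\cdot\gamma'=\int_S\gamma\gamma'$. The \emph{Mukai form} on $V$ is
\begin{equation*}
(r+\lambda+s\pt,\;r'+\lambda'+s'\pt)=rs'+r's-\lambda\cdot\lambda',\qquad \lambda,\lambda'\in H^2(S,\C).
\end{equation*}
A \emph{matching} $P$ is a set, possibly empty, of disjoint pairs in $\{1,\dots,n\}$. We write $i\notin P$ if $i$ lies in none of the pairs.

\begin{theorem}\label{thm-main}
Let $\beta$ be primitive, let $\gamma_i\in H^{2d_i}(S,\C)$, and let $\sum a_i=0$. Then
\begin{equation*}
\br{\gamma_1[a_1]\cdots\gamma_n[a_n]}_\beta=[q^{\beta\cdot\beta/2}]\,\frac1{\Theta^2\Delta}\sum_{P}\prod_{\{i,j\}\in P}(\gamma_i,\gamma_j)\frac{\varphi_{a_i,a_j}}{a_i^{d_i}a_j^{d_j}}\prod_{i\notin P}(\gamma_i\cdot\beta)\frac{\varphi_{a_i}}{a_i},
\end{equation*}
where $P$ runs over all matchings, and the quotients are taken as polynomials in the weights.
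\end{theorem}

\subsubsection{Earlier work}
A formula of this shape was conjectured by Oberdieck \cite{O1}, in terms of an operator on the cohomology of the Hilbert schemes of points $S^{[d]}$. Its link with $S\times\PP^1$ was proposed in \cite{OP}. The functions (\ref{eq-phi}) were found by van Ittersum, Oberdieck and Pixton \cite{IOP}, who proved their polynomiality and their quasi-Jacobi property. Up to sign conventions, Theorem \ref{thm-main} is the explicit conjecture of \cite{IOP}. In that paper $\varphi_{m,n}$ is the series without constant term in $q$ that solves
$$D\varphi_{m,n}=D\varphi_mD\varphi_n+mn\varphi_m\varphi_nD^2\Theta/\Theta.$$
This agrees with (\ref{eq-phi}) by the equation $D^2\varphi_m=m^2\varphi_mD^2\Theta/\Theta$ proved there.

The case $n=0$ is the Katz--Klemm--Vafa formula, proved in \cite{MPT}. We use it as an input. The case $\beta\cdot\beta=-2$ is Maulik's calculation for the $A_1$ surface \cite{M}. Oberdieck solved the theory of $S\times\PP^1$ in degrees one and two over $\PP^1$ \cite{O2}, and later proved quasi-Jacobi properties and holomorphic anomaly equations in all degrees \cite{O4}. We know of no earlier proof of the formula in arbitrary degree.

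By Nesterov's wall-crossing and the GW/PT correspondence (see \cite{N,O4}), the correlators govern reduced quantum multiplication by divisors on $S^{[d]}$, in classes primitive over $S$. This was the motivation for the conjecture. We neither use nor reprove those correspondences, and we do not treat imprimitive $\beta$.

\subsection{Technique of Proof}\label{sec-technique}

\subsubsection{Double Hurwitz numbers}
Johnson \cite{J} starts from a vacuum expectation on the infinite wedge, with one operator for each ramification point. A commutator replaces two operators by a single one, whose energy is the sum of theirs, and produces a scalar factor. Repeating this leaves a one-point function and a closed formula.

\subsubsection{The K3 case}
For a K3 surface the operators are not known in advance, so the rule that merges two insertions has to come from geometry. We find such a rule only for two copies of the fibre class $F$ of an elliptic fibration (Lemma \ref{lem-merge}).

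The main point of the paper is that this one rule suffices. Commutators with quadratic operators on the Fock space show that the correlators are invariant under the stabilizer of $\beta$ in the orthogonal group of $V$. Up to scale, that group moves $F$ to a general isotropic vector. An invariant tensor of order at least three is determined by its values when two arguments are the same isotropic vector. Together these facts reduce everything to five insertions. The commutator with the cut-and-join operator then determines the remaining unknown series.

\subsubsection{Sources}
The commutation relations are the reduced version of the commutativity of the quantum double ramification hierarchy of Buryak and Rossi \cite{BR1}. The orthogonal symmetry is part of the Looijenga--Lunts--Verbitsky algebra, whose action on the Fock space is described in \cite{O3}. The use of Lehn's operator \cite{L} to constrain the functions $\varphi$ comes from \cite{O1}, and recursions like the one in Lemma \ref{lem-explicit} appear in \cite{IOP}. Moving insertions onto a copy of $\PP^1\times E$ is a technique of \cite{MPT}.

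\section{Correlators and the Fock space}\label{sec-fock}

\subsection{Known results}

\subsubsection{The double ramification cycle}
For a subset $I$ of the markings, write $a_I=(a_i)_{i\in I}$ and $\Sigma_I=\sum_{i\in I}a_i$.
\begin{enumerate}
\item[(D1)] We have $\DR_g(-a)=\DR_g(a)$ and $\DR_g(0,\dots,0)=(-1)^g\lambda_g$, and $\DR_g(a,0)$ is the pullback of $\DR_g(a)$. On a separating boundary divisor with markings $I\sqcup J$, the cycle restricts to $\DR_{g_1}(a_I,-\Sigma_I)\times\DR_{g_2}(a_J,-\Sigma_J)$. See \cite{JPPZ,BR2}.
\item[(D2)] The cycle $\DR_g(a)$ is polynomial in $a$ (Pixton and Zagier; see \cite{Sp}).
\item[(D3)] Suppose all $a_i\neq0$, and add markings $x,y$ of weight zero. Then on $\Mbar_{g,n+2}$,
\begin{equation*}
\sum\operatorname{sgn}(\Sigma_I)\frac{|k_1\cdots k_r|}{r!}\,\DR_{g_1}(0_x,a_I,-k)\boxtimes\DR_{g_2}(0_y,a_J,k)=0 .
\end{equation*}
The sum is over $I\sqcup J=\{1,\dots,n\}$, over tuples $k$ of $r\ge1$ nonzero integers of one sign with sum $\Sigma_I$, and over $g_1+g_2+r-1=g$. The symbol $\boxtimes$ denotes pushforward under gluing at the $r$ pairs of points. See \cite[Corollary 2.2]{BSSZ} and \cite{BR1}.
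\end{enumerate}

\subsubsection{Reduced Gromov--Witten theory}
Our reference is \cite{MPT}. Reduced invariants are unchanged by deformations in which $\beta$ stays algebraic, and for primitive $\beta$ they vanish if $\beta\cdot\beta<-2$. So we may assume that $S$ is elliptic, with section $B$ and fibre class $F$, and that $\beta$ is one of the classes
$$\beta_h=B+hF,\qquad \beta_h\cdot\beta_h=2h-2,\qquad h\geq 0.$$
A correlator with no subscript denotes $\sum_hq^{h-1}\br{\cdots}_{\beta_h}$. It lies in $\RR=\C[[z,q]][z^{-1},q^{-1}]$.
\begin{enumerate}
\item[(G1)] The invariants are unchanged by reflection in an integral $(-2)$-class orthogonal to $B$ and $F$, since this is a monodromy transformation.
\item[(G2)] The reduced Gromov--Witten classes on $\Mbar_{g,n}$ satisfy the unit and divisor axioms. They satisfy the splitting axioms, with one vertex carrying $\beta$ and the reduced class, and the other carrying constant maps. A constant vertex of genus $g$ contributes the scalar $\int_Sc_2(S)^g\prod\gamma_i$.
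\item[(G3)] Degenerate $S$ to the normal cone of a smooth fibre $E$, obtaining $S\cup_E(\PP^1\times E)$. The degeneration formula holds, also with classes pulled back from $\Mbar_{g,n}$. It uses the reduced class on $S$ relative to $E$, and the ordinary virtual class on $\PP^1\times E$ relative to $E$. See also \cite{BB}.
\item[(G4)] The empty correlator is $K=1/(\Theta^2\Delta)$.
\end{enumerate}
By (D1) and (G2), an insertion $\lambda[0]$ with $\lambda\in H^2$ can be removed at the cost of a factor $z\,\lambda\cdot\beta$. We call this the divisor equation.

\subsection{Commutation relations}
Let $e_s$ and $e^s$ be bases of $V$ that are dual under $\gamma\cdot\gamma'$. For $c\neq0$, let $\sum^*_{k+l=c}$ denote $\operatorname{sgn}(c)$ times the sum over nonzero integers $k,l$ of the same sign as $c$. In the next lemma, dots stand for the insertions that are not altered.

\begin{lemma}\label{lem-comm}
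Let $\gamma_1[a_1],\dots,\gamma_n[a_n]$ have nonzero weights with sum zero. For $\eta,\eta'\in V$,
\begin{equation}\label{eq-quad}
\sum_ia_i\br{\eta[0]\,(\eta'\gamma_i)[a_i]\cdots}_\beta=\sum_ia_i\br{\eta'[0]\,(\eta\gamma_i)[a_i]\cdots}_\beta .
\end{equation}
For $\lambda\in H^2$, we have the cut-and-join equation
\begin{multline}\label{eq-cj}
\frac{d}{dz}\sum_ia_i\br{(\lambda\gamma_i)[a_i]\cdots}_\beta
=(\lambda\cdot\beta)\Bigg(\sum_{i<j}(a_i+a_j)\br{(\gamma_i\gamma_j)[a_i+a_j]\cdots}_\beta\\
-\frac12\sum_{i,s}\ssum_{k+l=a_i}kl\,\br{(\gamma_ie_s)[k]\,e^s[l]\cdots}_\beta\Bigg).
\end{multline}
\end{lemma}

\begin{proof}
Integrate (D3) against the reduced class and split it by (G2). Each vertex has $m\ge3$ special points, namely $x$ or $y$, a node, and one of the original markings. On a constant vertex of genus $g'$, the double ramification cycle has dimension $2g'-3+m$.

First insert $\eta$ at $x$ and $\eta'$ at $y$. The constant vertex must have $g'=0$ and $m=3$, so it carries a single marking $i$. Its coefficient in (D3) is $a_i$ if it contains $x$, and $-a_i$ if it contains $y$. This gives (\ref{eq-quad}).

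Next insert $1$ at $x$ and $\lambda$ at $y$, and multiply by the class $\psi_x$ of $\Mbar_{g,n+2}$. If $y$ lies on the constant vertex, that vertex is as before, and forgetting $x$ from the other vertex gives the factor $2g-2+n$. If $x$ lies on the constant vertex, then $g'=0$ and $m=4$, and forgetting $y$ gives $\lambda\cdot\beta$. In this case the constant vertex has either two original markings and one node, or one original marking and two nodes. These are the two sums on the right of (\ref{eq-cj}). In the second, the reduced vertex has genus $g-1$, which accounts for the minus sign.
\end{proof}

\subsubsection{The Fock space}\label{sec-operators}
The Fock space of $V$ carries operators $\alpha_a(\gamma)$, for $a\ne0$, with
$$[\alpha_a(\gamma),\alpha_b(\gamma')]=-a\,\delta_{a+b,0}\,\gamma\cdot\gamma'.$$
When $V$ is one-dimensional, it is the charge zero infinite wedge. Normal ordering places positive indices on the right. Summing over all basis indices and all nonzero weights of total zero, define
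\begin{align*}
\E_\beta&=\sum\frac1{n!}\br{e_{s_1}[a_1]\cdots e_{s_n}[a_n]}_\beta:\!\alpha_{a_1}(e^{s_1})\cdots\alpha_{a_n}(e^{s_n})\!:,\\
\mathcal L(\lambda)&=\frac12\sum\Big(\int_S\lambda e_se_t\Big):\!\alpha_a(e^s)\alpha_{-a}(e^t)\!:,\\
\mathcal F_2&=\frac16\sum\Big(\int_Se_re_se_t\Big):\!\alpha_a(e^r)\alpha_b(e^s)\alpha_c(e^t)\!:.
\end{align*}
Then (\ref{eq-cj}) is the expansion of
\begin{equation}\label{eq-opcj}
[\mathcal L(\lambda),\E_\beta']=(\lambda\cdot\beta)\,[\mathcal F_2,\E_\beta].
\end{equation}
Single contractions on the right give the join terms, and double contractions give the cut terms. Likewise (\ref{eq-quad}) implies that $\mathcal L(\lambda)$ commutes with $\E_\beta$ when $\lambda\cdot\beta=0$. In the proofs we work with the expanded forms.

\subsection{Orthogonal symmetry}
For $a\ne0$, let $\sigma_a$ act on $H^{2d}(S)$ by $a^{d-1}$. Let $\sigma_0$ be the projection of $V$ onto $H^2$. Define
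$$T_\beta(\gamma_1[a_1]\cdots\gamma_n[a_n])=\br{(\sigma_{a_1}\gamma_1)[a_1]\cdots(\sigma_{a_n}\gamma_n)[a_n]}_\beta,\qquad T=\sum_hq^{h-1}T_{\beta_h}.$$
For fixed weights, $T_\beta$ is a multilinear form on $V$. Let $G_\beta$ be the stabilizer of $\beta$ in the orthogonal group $O(V)$ of the Mukai form.

\begin{lemma}\label{lem-inv}
The form $T_\beta$ is invariant under $G_\beta$.
\end{lemma}

\begin{proof}
By the divisor equation we may assume that all weights are nonzero. Identify $\mathfrak{so}(V)$ with $\bigwedge^2V$ by $(v\wedge w)\gamma=(w,\gamma)v-(v,\gamma)w$. The Lie algebra of $G_\beta$ is then $\bigwedge^2(\beta^\perp)$.

The dimension constraint says that $\pt\wedge1$ annihilates $T_\beta$. Let $\lambda\in H^2\cap\beta^\perp$. The element $\lambda\wedge\pt$ is cup product with $\lambda$, and $\sigma_a(\lambda\gamma)=a\lambda\,\sigma_a\gamma$. Take $\eta'=\lambda$ in (\ref{eq-quad}), with $\eta\in H^2$ and $\eta\cdot\beta\ne0$. This shows that $\lambda\wedge\pt$ annihilates $T_\beta$.

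If $\lambda\cdot\lambda\ne0$, then $\lambda\wedge\pt$, $\pt\wedge1$ and $\lambda\wedge1$ span a copy of $\mathfrak{sl}_2$. In a finite-dimensional representation, a highest weight vector of weight zero is invariant. So $\lambda\wedge1$ annihilates $T_\beta$, and by linearity it does so for all $\lambda\in H^2\cap\beta^\perp$. Finally, $[\lambda\wedge\pt,\lambda'\wedge1]$ equals $\pm\lambda\wedge\lambda'$ modulo $\pt\wedge1$. Hence the whole Lie algebra annihilates $T_\beta$.

The group $G_\beta$ has two components, distinguished by the determinant, and (G1) supplies an element of the second.
\end{proof}

For a matching $P$, put $m_P=\prod_{\{i,j\}\in P}(\gamma_i,\gamma_j)\prod_{i\notin P}\gamma_i\cdot\beta$.

\begin{lemma}\label{lem-fft}
Every $G_\beta$-invariant multilinear form on $V$ is a linear combination of the $m_P$.
\end{lemma}

\begin{proof}
An invariant form gives an $O(V)$-equivariant regular map from the orbit of $\beta$ to $(V^*)^{\otimes n}$. The orbit is either a closed quadric or the isotropic cone without its vertex. The cone is normal, so in both cases the map extends to the closure. Since $O(V)$ is reductive, it extends further to an equivariant polynomial map on $V$. Now apply Weyl's first fundamental theorem for $O(V)$.
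\end{proof}

\section{The main formula}\label{sec-main}

Throughout, $\Gamma$ is a list of insertions $\gamma_j[a_j]$, and $J$ runs over the subsets of its index set. We write $\Gamma\setminus J$ for the list with the entries in $J$ deleted, and set $F_J=\prod_{j\in J}\gamma_j\cdot F$.

\subsection{The merging rule}

\begin{definition}
An $\RR$-valued function $X$ on lists of total weight zero \emph{merges} if there are series $C(a,b;a_J)\in\RR$, depending only on the weights shown, such that
\begin{equation}\label{eq-merge}
X(F[a]F[b]\,\Gamma)=\sum_JF_J\,C(a,b;a_J)\,X\big(F[a+b+\Sigma_J]\;\Gamma\setminus J\big).
\end{equation}
\end{definition}

\begin{lemma}\label{lem-elim}
Suppose there is a function $R$ on all lists such that
\begin{align}
X(F[a]\,\Gamma)&=\sum_JF_J\,A(a;a_J)\,R(\Gamma\setminus J),\label{eq-one}\\
X(F[a]F[b]\,\Gamma)&=\sum_JF_J\,A(a,b;a_J)\,R(\Gamma\setminus J),\label{eq-two}
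\end{align}
where the coefficients depend only on the weights shown and each $A(a;\emptyset)$ is a unit of $\RR$. Then $X$ merges.
\end{lemma}

\begin{proof}
The system (\ref{eq-one}) is triangular. Let $\Gamma$ have total weight $-a$. By induction on its length, $R(\Gamma)$ is a combination of the terms $F_J\,X(F[a+\Sigma_J]\;\Gamma\setminus J)$, with coefficients depending only on $a$ and $a_J$. Substitute this into (\ref{eq-two}).
\end{proof}

\begin{lemma}\label{lem-merge}
The correlator merges, and so does $T$.
\end{lemma}

\begin{proof}
Apply (G3) to a correlator with $r=1$ or $2$ distinguished insertions of $F$. Lift those to the strict transform of $E\times\mathbb A^1$, which meets the special fibre only in $\PP^1\times E$. Pull back all other classes from $S$. On $\PP^1\times E$, the class $\gamma_j$ then becomes a constant plus $(\gamma_j\cdot F)\omega$, where $\omega$ is the point class of $E$.

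Since $\beta_h\cdot F=1$, the curve breaks into two connected parts joined at one node. By (D1), the double ramification cycle splits as a product. Let $J$ be the set of undistinguished markings on $\PP^1\times E$, and let $g'$ be the genus of that part. Its virtual dimension is $g'+1+r+|J|$. Its integrand has complex degree at most $g'+r+|J|+1$, the last unit coming from the node. So every marking in $J$ must carry $\omega$, and so must the node.

This gives (\ref{eq-one}) and (\ref{eq-two}), where $R$ is the series of $S$ relative to $E$ with the class $1$ at the node. The series $A(a;\emptyset)$ is $z$ times a power series with constant term $1$, which counts the line $\PP^1\times\{e\}$ through a given point of $E$. Lemma \ref{lem-elim} therefore applies. The statement for $T$ follows because $\sigma_aF=F$ and $(\sigma_a\gamma)\cdot F=\gamma\cdot F$.
\end{proof}

\subsubsection{Classes orthogonal to $F$}
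By the divisor equation, the genus zero part of a correlator of $n$ copies of $F$ is $z^{n-2}/\Delta$. So we may define $f_a=z+O(z^3)$ by
$$\br{F[a]F[-a]}=Kf_a^2.$$
Then $f_a$ is a unit, $f_{-a}=f_a$, and $f_0=z$.

\begin{lemma}\label{lem-perp}
If every class in $\Gamma$ satisfies $\gamma_j\cdot F=0$, there is a series $\nbr\Gamma$ such that
$$\br{\Gamma\,F[c_1]\cdots F[c_r]}=K\,\nbr\Gamma\,f_{c_1}\cdots f_{c_r}$$
whenever $r\ge0$ and the total weight is zero. Each coefficient of $\nbr\Gamma$ is polynomial in the weights of $\Gamma$, and $\nbr\emptyset=1$.
\end{lemma}

\begin{proof}
Only $J=\emptyset$ contributes to (\ref{eq-merge}). Write $C(a,b)$ for its coefficient. From
$$\br{F[a]F[b]F[-a-b]}=C(a,b)Kf_{a+b}^2$$
we see that $C(a,b)=C(-a,-b)=z+O(z^3)$. Also $C(a,-a)=f_a^2/z$. Now merge the insertions of $\br{F[a]F[b]F[-a]F[-b]}$ in pairs, in two ways. This gives $C(a,b)^2f_{a+b}^2=f_a^2f_b^2$, so $C(a,b)=f_af_b/f_{a+b}$.

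The formula follows for $r\ge1$ by merging the copies of $F$, and for $r=0$ by the divisor equation. Polynomiality follows from (D2), applied first to $f_a$ and then to the case $r=1$.
\end{proof}

\subsection{One and two pairs}
Fix isotropic classes $v,\bar v\in H^2(S,\C)$, orthogonal to $B$ and $F$, with $(v,\bar v)=1$. Define
$$f_{a,b}=\nbr{v[a]\,\bar v[b]},\qquad u_a=af_a,\qquad u_{a,b}=ab\,f_{a,b}.$$
Isometries fixing $B$ and $F$ carry the pair $(v,\bar v)$ to $(\bar v,v)$ and to $(1,\pt)$. By Lemma \ref{lem-inv}, $f_{a,b}$ is symmetric, and $u_{a,b}=b^2\nbr{1[a]\,\pt[b]}$ when $ab\neq0$. When $ab=0$, the divisor equation gives $f_{a,b}=0$.

\begin{lemma}\label{lem-pairs}
We have $u_1=\Theta$, and for every $c\ne0$,
\begin{equation}\label{eq-R}
u_{c+1}=\frac1c\,\Theta u_c'+\Theta'u_c+\ssum_{k+l=c}\frac{u_ku_{1,l}}{l}.
\end{equation}
There are series $\xi_a=-\xi_{-a}$ such that, for $ab\ne0$,
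\begin{equation}\label{eq-Q}
(a+b)\,u_{a,b}=au_a\xi_b+bu_b\xi_a .
\end{equation}
Finally, for nonzero weights,
\begin{equation}\label{eq-factor}
b^2\nbr{1[a]\,\pt[b]\,v[c]\,\bar v[d]}=u_{a,b}\,f_{c,d}.
\end{equation}
\end{lemma}

\begin{proof}
We always take $\lambda=F$ in (\ref{eq-cj}). Since $F\cdot\beta_h=1$, the equation can be summed over $h$. For the list $1[1]F[-1]$ it says that $Kf_1^2$ is independent of $z$. Hence $Kf_1^2=1/\Delta$ and $u_1=\Theta$.

Let $\Gamma$ be either empty or of the form $v[c]\bar v[d]$ with $cd\ne0$. Put
$$N=\nbr\Gamma,\qquad U(a,b)=b^2\nbr{1[a]\,\pt[b]\,\Gamma}.$$
Apply (\ref{eq-cj}) to $1[1]\,\Gamma\,F[c_1]\cdots F[c_r]$, and divide by $K\prod f_{c_j}$. The insertion $1[1]$ has no cut term, and cutting a class $\mu\in H^2$ produces $\mu\otimes\pt+\pt\otimes\mu$. So all classes that occur are orthogonal to $F$, and Lemma \ref{lem-perp} applies.

Three kinds of term depend on the $c_j$: the derivative of $f_{c_j}$, the join of $1[1]$ with $F[c_j]$, and the cut of $F[c_j]$. The equation thus says that $\sum_jY(c_j)$ is the same for all tuples of nonzero integers with the prescribed sum, where
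$$Y(c)=\frac1{f_c}\Bigg(N\Theta f_c'-Nu_{c+1}+\ssum_{k+l=c}\frac{u_kU(1,l)}l\Bigg).$$
Adjoining $1,-1$ to a tuple gives $Y(-1)=-Y(1)$. Replacing an entry $c$ by $|c|$ entries equal to $\pm1$ then gives $Y(c)=cY(1)$.

For empty $\Gamma$, the relation $Y(-1)=-Y(1)$ reads $u_2=2\Theta\Theta'$. So in general $Y(1)=-N\Theta'$, and
\begin{equation}\label{eq-RG}
\ssum_{k+l=c}\frac{u_kU(1,l)}l=N\Big(u_{c+1}-\frac1c\Theta u_c'-\Theta'u_c\Big).
\end{equation}
For empty $\Gamma$ this is (\ref{eq-R}).

Next apply (\ref{eq-quad}), with $\eta=\pt$ and $\eta'=F$, to $1[a]\,1[b]\,\Gamma\,F[c_1]F[c_2]$. The isometry exchanging $1$ and $\pt$ shows that $U(a,b)=U(b,a)$, and we obtain
\begin{equation}\label{eq-QG}
(a+b)\,U(a,b)=au_a\xi^\Gamma_b+bu_b\xi^\Gamma_a,\qquad \xi^\Gamma_a=\frac az\nbr{\pt[0]\,1[a]\,\Gamma}.
\end{equation}
For empty $\Gamma$ this is (\ref{eq-Q}), and the case $b=-a$ shows that $\xi_a$ is odd in $a$.

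The system (\ref{eq-RG}) is triangular in the unknowns $U(1,l)$. Comparing with empty $\Gamma$ gives $U(1,l)=Nu_{1,l}$ for all $l\ne0$. Equation (\ref{eq-QG}) at $(1,1)$, and then at $(1,b)$, gives $\xi^\Gamma_b=N\xi_b$. Hence $U(a,b)=Nu_{a,b}$ when $a+b\ne0$. Polynomiality extends this to $a+b=0$, which proves (\ref{eq-factor}).
\end{proof}

\subsection{The algorithm}
For a list $\Gamma$ of any total weight, and $\phi\in\C[[z,q]][z^{-1}]$, define
\begin{equation*}
W_\phi(\Gamma)=\sum_{h\ge0}q^{h-1}\,[q^{h-1}]\Bigg(\phi K\sum_P\prod_{\{i,j\}\in P}(\gamma_i,\gamma_j)f_{a_i,a_j}\prod_{i\notin P}(\gamma_i\cdot\beta_h)f_{a_i}\Bigg),
\end{equation*}
and put $W=W_1$. The coefficient of $q^{h-1}$ in $W$ is invariant under $G_{\beta_h}$. We will show that $T=W$ on lists of total weight zero, by running the merging rule on both sides.

\begin{lemma}\label{lem-W}
The function $W$ merges.
\end{lemma}

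\begin{proof}
Write $f_M=\prod_{j\in M}f_{a_j}$. Since $\gamma\cdot\beta_h=\gamma\cdot\beta_1+(h-1)\,\gamma\cdot F$, we have
$$W_\phi(\Gamma)=\sum_MF_M\,D^{|M|}\big(\phi\,f_M\,G(\Gamma\setminus M)\big),$$
where $G$ is $K$ times the sum over matchings formed with $\beta_1$. Put $\phi_\emptyset=\phi$, and $\phi_J=D^{|J|-1}(f_JD\phi)$ for $J\neq\emptyset$. For any series $G$,
\begin{equation}\label{eq-lagrange}
D^{|M|}(\phi f_MG)=\sum_{J\subset M}\phi_J\,D^{|M\setminus J|}(f_{M\setminus J}G).
\end{equation}
To see this, take variables with $\epsilon_j^2=0$, and let $\tilde q$ solve $\tilde q=q\exp\sum_j\epsilon_jf_{a_j}(\tilde q)$. Write $\epsilon_J=\prod_{j\in J}\epsilon_j$. The two forms of Lagrange inversion give
$$\phi(\tilde q)=\sum_J\epsilon_J\phi_J,\qquad G(\tilde q)\,D\log\tilde q=\sum_M\epsilon_MD^{|M|}(f_MG).$$
Multiplying them gives (\ref{eq-lagrange}). It follows that $W_\phi(\Gamma)=\sum_JF_J\,\phi_J\,W(\Gamma\setminus J)$.

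An insertion $F[a]$ is either unmatched or matched with some $\gamma_j$, so
$$W(F[a]\,\Gamma)=W_{f_a}(\Gamma)-\sum_j(\gamma_j\cdot F)\,W_{f_{a,a_j}}(\Gamma\setminus\{j\}).$$
This proves (\ref{eq-one}), for all weights, with $R=W$ and $A(a;\emptyset)=f_a$. Applying it twice gives (\ref{eq-two}), because $F\cdot F=0$. Now use Lemma \ref{lem-elim}.
\end{proof}

\begin{lemma}\label{lem-TW}
On lists of total weight zero, $T=W$.
\end{lemma}

The proof is by induction on the number $n$ of insertions. Fix the weights and $\beta=\beta_h$, and let $\delta$ be the coefficient of a monomial $z^kq^{h-1}$ in $T-W$. By Lemma \ref{lem-inv}, it is a $G_\beta$-invariant $n$-linear form.

\subsubsection{At most five insertions}
By Lemma \ref{lem-fft}, $\delta=\sum c_Pm_P$. Since $n\le5$, a matching $P$ has at most two pairs. Insert $v,\bar v$ at its first pair, $1,\pt$ at its second, and $F$ at every unmatched index. On this list $m_P=1$, and all the other forms $m_{P'}$ vanish.

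On the same list $T$ and $W$ agree. If a matched index has weight zero, both vanish. Otherwise they agree by Lemma \ref{lem-perp}, the definition of $f_{a,b}$, and (\ref{eq-factor}). So every $c_P$ is zero.

\subsubsection{Inductive step}
Let $n\ge6$, and suppose $T=W$ on shorter lists.

We first claim that $T$ and $W$ have the same coefficients $C(a,b;a_J)$ when $|J|\le n-4$. Apply (\ref{eq-merge}) to the list consisting of $F[a]$, $F[b]$, the insertions $B[a_j]$ for $j\in J$, and one more insertion $F[c]$ that makes the total weight zero. This list is shorter than $n$. The coefficient $C(a,b;a_J)$ appears multiplied by the unit $Kf_c^2$, and all other nonzero terms involve proper subsets of $J$. The claim follows by induction on $|J|$.

If two of $\gamma_3,\dots,\gamma_n$ are orthogonal to $F$, only sets with $|J|\le n-4$ contribute to (\ref{eq-merge}). Hence $\delta(F,F,\gamma_3,\dots,\gamma_n)=0$ for such classes. By Witt's theorem, $G_\beta$ is transitive on the isotropic vectors $w\in V$ with $w\cdot\beta=1$. Therefore, for isotropic $w$ with $w\cdot\beta\ne0$,
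\begin{equation}\label{eq-vanish}
\delta(w,w,\gamma_3,\dots,\gamma_n)=0\quad\text{if two of the $\gamma_j$ lie in $w^\perp$.}
\end{equation}

We now remove the condition on the $\gamma_j$. Put $m=n-2\ge4$, and identify $V^*$ with $V$ by the Mukai form. The $m$-linear forms that vanish whenever two arguments lie in $w^\perp$ make up the space
$$\mathcal V_w=\sum_{i=1}^m w^{\otimes(i-1)}\otimes V\otimes w^{\otimes(m-i)}.$$
On the smooth quadric $Q\subset\PP(V)$ of isotropic lines, these spaces form a subbundle $\mathcal V$ of a trivial bundle, with a resolution
$$0\to\OO(-m)^{\oplus(m-1)}\to\big(V\otimes\OO(1-m)\big)^{\oplus m}\to\mathcal V\to0.$$
Equation (\ref{eq-vanish}) holds on a dense subset of $Q$, so $w\mapsto\delta(w,w,\cdot)$ is a global section of $\mathcal V(2)$. We have $H^0(Q,\OO(3-m))=0$ because $m\ge4$, and $H^1(Q,\OO(2-m))=0$ because $Q$ is a hypersurface of dimension $22$. So the section is zero. The same argument applies to any two of the $n$ slots.

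\subsubsection{Termination}
We have shown that $\delta$ vanishes whenever two of its arguments are the same isotropic vector. Fix all but three arguments, leaving a trilinear form $t$. A quadratic form that vanishes on $Q$ is a multiple of the Mukai form. So there are linear forms $A_1,A_2,A_3$ such that, for all $w,y\in V$,
$$t(y,w,w)=(w,w)A_1(y),\quad t(w,y,w)=(w,w)A_2(y),\quad t(w,w,y)=(w,w)A_3(y).$$
Setting $y=w$ shows that the $A_i$ are equal, say to $A$. Differentiating $t(w,w,w)=(w,w)A(w)$ in the direction $y$ gives
$$(w,w)A(y)=(w,y)A(w).$$
Choosing $w$ non-isotropic and orthogonal to $y$ shows that $A=0$.

Thus $\delta$ is alternating. For $n\ge2$, each $m_P$ is symmetric in some two arguments, so its antisymmetrization vanishes. By Lemma \ref{lem-fft}, $\delta=0$. This proves Lemma \ref{lem-TW}. \qed

\subsection{Identifying the series}
It remains to show that $u_a=\varphi_a$ and $u_{a,b}=\varphi_{a,b}$. Put $p=\Theta'/\Theta$. We use the heat equation and the Frobenius--Stickelberger addition formula, in the forms
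\begin{gather}
D\Theta=\tfrac12\Theta''-\tfrac18E_2\Theta,\label{eq-heat}\\
\big(p(x)+p(z)-p(x+z)\big)^2+p'(x)+p'(z)+p'(x+z)=\tfrac14E_2.\label{eq-FS}
\end{gather}

\begin{lemma}\label{lem-explicit}
The series $\varphi_c$ and $\varphi_{1,l}$ satisfy the recursion (\ref{eq-R}) for every $c\ne0$.
\end{lemma}

\begin{proof}
Let $y=\Theta(x)/\Theta(x+z)$ and $L=\log y$. Then $L_x=p(x)-p(x+z)$ and $L_z=-p(x+z)$. By Lagrange inversion, the inverse function is $x=\sum_{m\ge1}\varphi_my^m/m$. Implicit differentiation gives
$$\sum_{m\ge1}\varphi_my^m=\frac1{L_x},\qquad\sum_{m\ge1}\frac{\varphi_m'}my^m=-\frac{L_z}{L_x},\qquad\sum_{m\ge1}\frac{D\varphi_m}my^m=-\frac{DL}{L_x}.$$
Set $Z=\sum_{l\ge1}\varphi_{1,l}\,y^{l+1}/l$. Multiply the recursion by $y^c$ and sum over $c>0$. The result is equivalent to
$$Z=1-y\,\Theta(z)\big(p(x)+p(z)\big).$$
Both sides vanish at $x=0$, so we compare their derivatives in $x$. Since $\varphi_1=\Theta(z)$, the definition of $\varphi_{1,l}$ gives
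$$\partial_yZ=\frac{D\Theta(z)-\Theta(z)DL}{L_x}.$$
Using $\partial_x=yL_x\partial_y$, the identity to be proved becomes
$$\big(p(x)-p(x+z)\big)\big(p(x)+p(z)\big)+p'(x)=D\log\frac{\Theta(x)}{\Theta(x+z)\Theta(z)}.$$
By (\ref{eq-heat}), $D\log\Theta=\frac12(p'+p^2)-\frac18E_2$. After this substitution the identity is (\ref{eq-FS}). This settles $c>0$.

Each coefficient of $\varphi_k\varphi_{1,l}/l$ is a polynomial in $k,l$ that is divisible by $kl$. For such a polynomial, $\sum^*_{k+l=c}$ is given by one polynomial in $c$ for both signs of $c$. Both sides of the recursion are therefore polynomial in $c$, and the case $c<0$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We know that $u_1=\Theta=\varphi_1$. The recursion (\ref{eq-R}) at $c=1$ and $c=-2$ gives
$$u_2=\varphi_2=2\Theta\Theta',\qquad u_{1,-1}=\varphi_{1,-1}=1+\Theta\Theta''-\Theta'^2.$$

To find $u_{1,1}$, apply (\ref{eq-cj}) with $\lambda=F$ to $1[2]F[-1]F[-1]$:
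$$\frac{u_2'}\Delta=\frac2\Delta-\frac12\sum_s\br{e_s[1]\,e^s[1]\,F[-1]F[-1]}.$$
We evaluate the last sum by Lemma \ref{lem-TW}. The contractions needed are
\begin{align*}
\sum_s(e_s,e^s)&=2-22,&\sum_s(e_s\cdot\beta_h)(e^s\cdot\beta_h)&=2h-2,\\
\sum_s(e_s,F)(e^s\cdot\beta_h)&=-1,&\sum_s(e_s,F)(e^s,F)&=0.
\end{align*}
Since $f_{1,-1}=-u_{1,-1}$, the sum equals $(4u_{1,-1}-20u_{1,1})/\Delta+2D(\Theta^2/\Delta)$. Hence
$$10u_{1,1}=4\Theta\Theta''+2\Theta D\Theta-E_2\Theta^2=10\,\Theta D\Theta,$$
where the last step uses (\ref{eq-heat}). So $u_{1,1}=\varphi_{1,1}$, and (\ref{eq-Q}) gives $\xi_1=D\varphi_1$.

Suppose now that $u_c=\varphi_c$ for $|c|\le m+1$, and that $u_{1,l}=\varphi_{1,l}$ and $\xi_l=D\varphi_l$ for $0<|l|\le m$. We have just shown this for $m=1$. The recursion (\ref{eq-R}) at $c=m+1$ determines $u_{m+2}$, and at $c=-m-2$ it then determines $u_{1,-m-1}$. Equation (\ref{eq-Q}) at $(1,-m-1)$ determines $\xi_{\pm(m+1)}$, and at $(1,m+1)$ it determines $u_{1,m+1}$. By Lemma \ref{lem-explicit} and (\ref{eq-phi}), the series $\varphi_c$, $\varphi_{1,l}$ and $D\varphi_l$ satisfy the same equations. So the hypothesis holds for all $m$.

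Equation (\ref{eq-Q}) now gives $u_{a,b}=\varphi_{a,b}$ when $ab(a+b)\ne0$, and polynomiality gives it for all $a,b$. For nonzero weights, the theorem is then Lemma \ref{lem-TW}. For $n\ge2$ it extends to all weights by (D2), and for $n=1$ it is the divisor equation.
\end{proof}

\subsection{Examples}

\begin{example}
With one point and one unit there is a single nonzero term:
$$\br{\pt[1]\,1[-1]}=\frac{1+\Theta\Theta''-\Theta'^2}{\Theta^2\Delta}.$$
\end{example}

\begin{example}
The recursion (\ref{eq-R}) at $c=2$ gives $\varphi_3=\Theta^2\Theta''+3\Theta\Theta'^2+\Theta^2D\Theta$. For triple covers of $\PP^1$ that are totally ramified over $0$, we get
$$\br{F[3]F[-1]F[-1]F[-1]}=\frac{\Theta^3\Theta''+3\Theta^2\Theta'^2+\Theta^3D\Theta}{3\Delta}.$$
\end{example}

\section{Consequences}\label{sec-consequences}\label{sec-cons}

\subsection{The operator $\E_\beta$}
A sum over matchings is the expansion of the exponential of a quadratic expression. Theorem \ref{thm-main} therefore identifies the operator of Section \ref{sec-operators}. In the formula below, $e_s$ and $e^s$ run over dual bases of $H^2(S,\C)$, and $a,b$ run over the nonzero integers.

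\begin{corollary}
The operator $\E_\beta$ is the coefficient of $q^{\beta\cdot\beta/2}$ in the energy zero part of
$$\frac1{\Theta^2\Delta}:\!\exp\Bigg(\sum_a\frac{\varphi_a}a\alpha_a(\beta)+\sum_{a,b}\varphi_{a,b}\bigg(\frac{\alpha_a(\pt)\alpha_b(1)}{b^2}-\sum_s\frac{\alpha_a(e_s)\alpha_b(e^s)}{2ab}\bigg)\Bigg)\!:.$$
In particular, this explicit operator satisfies (\ref{eq-opcj}).
\end{corollary}

For comparison, the operator $\E_0(z)$ used in \cite{J} is the energy zero part of
$$\frac1{\varsigma(z)}:\!\exp\sum_a\frac{\varsigma(az)}a\alpha_a\!:.$$
On a K3 surface, $\varsigma(az)$ is replaced by $\varphi_a$, and the exponent gains a quadratic term.

\subsection{Product formulas}

\begin{corollary}
If the $\gamma_i$ are pairwise orthogonal for the Mukai form, then
$$\br{\gamma_1[a_1]\cdots\gamma_n[a_n]}_\beta=[q^{\beta\cdot\beta/2}]\,\frac1{\Theta^2\Delta}\prod_i(\gamma_i\cdot\beta)\frac{\varphi_{a_i}}{a_i}.$$
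If $\beta\cdot\beta=-2$, then for arbitrary $\gamma_i$ the correlator is
$$\frac1{\varsigma(z)^{2}}\prod_i(\gamma_i\cdot\beta)\frac{\varsigma(a_iz)}{a_i}.$$
\end{corollary}

\begin{proof}
In the first case only the empty matching contributes. In the second we may set $q=0$ in (\ref{eq-phi}), where $\varphi_m=\varsigma(mz)$ and $\varphi_{m,n}=0$.
\end{proof}

The second formula recovers the one in \cite{M}. It has the same shape as the formula of \cite{GJV} for one-part double Hurwitz numbers.

\subsection{The lowest genus}

\begin{corollary}
Suppose the classes are $k$ copies of $1$, with weights $a_1,\dots,a_k$, together with $k$ copies of $\pt$ and some classes $\mu_j\in H^2$. Then the genus $g$ integral is a polynomial in the weights divisible by $a_1^2\cdots a_k^2$. It vanishes for $g<k$, and for $g=k$ it equals
$$k!\prod_{i=1}^ka_i^2\prod_j(\mu_j\cdot\beta)\;[q^{\beta\cdot\beta/2}]\,\frac1\Delta\Big(-\frac{DE_2}{24}\Big)^k.$$
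\end{corollary}

\begin{proof}
Every copy of $1$ must be matched with a copy of $\pt$, and $\varphi_{a,b}/b^2$ is divisible by $a^2$. From $\varphi_m=mz+m^3E_2z^3/24+O(z^5)$ we get $\varphi_{m,n}=m^2n^2z^4DE_2/24+O(z^6)$. So each pair raises the lowest genus by one. In gen
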